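# Optimal inapproximability of precedence-constrained scheduling and submodular linear ordering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-hard to beat the factor 2 for precedence-constrained scheduling, both for makespan on identical machines and for weighted completion time on one machine. No constant factor is achievable on related machines, or with a uniform communication delay, unless P = NP. These results answer questions from four of Schuurman and Woeginger's ten open problems. We also determine the approximation threshold of matroid linear ordering at every rational density, and prove that balanced biclique is NP-hard to approximate within $n^{1-\varepsilon}$.

All of these follow from one gap theorem for layered digraphs, which proves a strong form of a hypothesis of Bazzi and Norouzi-Fard. We derive it from the recent constant-factor hardness of uniform sparsest cut. The main step is a product construction that turns a multiplicative gap in edge expansion into an all-or-nothing gap in vertex expansion.

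## 1. Introduction

The minimum linear ordering problem (MLOP) for $f:2^E\to\mathbb R$ asks for an ordering of $E$ that minimizes the sum of $f$ over all prefixes. Iwata, Tetali and Tripathi [16] gave a 2-approximation for monotone submodular $f$. Farhadi, Gupta, Sun, Tetali and Wigal [11] refined it. For a matroid rank function their factor is
$$2-\frac{1+\operatorname{rk}(E)}{1+|E|}.$$
They proved that the matroid problem is NP-hard to solve exactly. They asked whether better approximations exist when the principal partition is trivial, that is, when $f(X)/|X|\ge f(E)/|E|$ for all nonempty $X$.

Behind this factor 2 lies an older question. Monotone submodular MLOP contains minimum latency set cover [11], which is the bipartite case of the scheduling problem $1|\mathrm{prec}|\sum w_jC_j$. The approximability of this problem, and of three makespan problems with precedence constraints, appears in the list of Schuurman and Woeginger [24, Problems 1, 2, 3 and 9].

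### Previous results

The table gives the best bounds known to us. Here $m$ is the number of machines, $K$ the number of distinct speeds, $c$ the communication delay, and $\rho=\operatorname{rk}(E)/|E|$.

| Problem | Algorithm | Previous NP-hardness | This paper |
|---|---|---|---|
| One machine, weighted completion time | $2$ [14] | exact solution [17] | $2-\varepsilon$ |
| Identical machines, makespan | $2$ [12] | $4/3-\varepsilon$ [17] | $2-\varepsilon$ |
| Related machines, makespan | $K+2\sqrt K+1$ [7]; $O(\log m/\log\log m)$ [18] | $4/3-\varepsilon$ [17] | $K+1-\varepsilon$ |
| Uniform delay, makespan | $O(\log c\log m)$ [9] | $5/4-\varepsilon$ [15] | every constant |
| Matroid MLOP | $2-\rho$ [11] | exact solution [11] | $2-\rho-\varepsilon$ |

Stronger lower bounds required stronger assumptions.

- Ambühl, Mastrolilli and Svensson [2] excluded a PTAS on one machine, assuming that SAT has no randomized subexponential algorithms.
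- Bansal and Khot [3] proved hardness $2-\varepsilon$ on one machine, and Svensson [25] did so on identical machines. Both assume a variant of the Unique Games Conjecture with an additional expansion promise. The recently announced Unique Games Theorem [23] does not include that promise.
- Bazzi and Norouzi-Fard [4] introduced a hypothesis about layered graphs. Under it they excluded every constant factor on related machines, and the factor $2-\varepsilon$ for preemptive scheduling on identical machines.
- Manurangsi [19] proved hardness $n^{1-\varepsilon}$ for biclique problems, assuming the Small-Set Expansion Hypothesis and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. In July 2026, balanced biclique was still not known to be NP-hard to approximate [20].

For delays that vary from arc to arc, see [8, 13]. Our result holds with a single delay.

### New results

All reductions below are deterministic and run in polynomial time.

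**Theorem 1.** For every fixed $\varepsilon>0$, it is NP-hard to approximate:

- **(a)** $1|\mathrm{prec}|\sum w_jC_j$ and minimum latency set cover within $2-\varepsilon$;
- **(b)** $P|\mathrm{prec},p_j=1|C_{\max}$ within $2-\varepsilon$;
- **(c)** $Q|\mathrm{prec}|C_{\max}$ with $K$ distinct speeds within $K+1-\varepsilon$, for every fixed $K$;
- **(d)** $P|\mathrm{prec},p_j=1,c|C_{\max}$ within any constant, and likewise when the number of machines is unlimited.

Parts (b) and (c) also hold when preemption is allowed.

In particular, Graham's list scheduling algorithm of 1966 has the best possible constant ratio unless P = NP.

**Theorem 2.** Fix a rational $\rho\in(0,1)$ and $\varepsilon>0$. Matroid MLOP is NP-hard to approximate within $2-\rho-\varepsilon$, even for transversal matroids with $\operatorname{rk}(E)=\rho|E|$ and $\operatorname{rk}(X)\ge\rho|X|$ for all $X\subseteq E$.

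So the guarantee of [11] is asymptotically optimal at every rational density, even when the principal partition is trivial.

**Theorem 3.** For every $\varepsilon>0$, maximum balanced biclique and maximum edge biclique are NP-hard to approximate within $n^{1-\varepsilon}$ on $n$-vertex bipartite graphs.

These theorems have a common source. A *layered digraph* has layers $L_0,\dots,L_d$, and each arc goes from some $L_j$ to $L_{j+1}$. An *ideal* is a vertex set that contains all in-neighbours of its members.

**Theorem 4 (layered gap).** Fix integers $d\ge1$ and $q\ge2$, and a rational $\delta\in(0,1)$. Given a layered digraph with $|L_0|=\dots=|L_d|=n$, it is NP-hard to distinguish the following cases.

- **Yes.** There are pairwise disjoint ideals $I_1,\dots,I_q$ with $|I_a\cap L_j|\ge(1/q-\delta)n$ for all $a$ and $j$.
- **No.** For all $j<d$, and all $A\subseteq L_j$ and $B\subseteq L_{j+1}$ with $|A|,|B|\ge\delta n$, there is an arc from $A$ to $B$.

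One may require $n$ to be a multiple of any fixed integer.

The hypothesis of [4] has the same No case. Its Yes case asks only for a nearly balanced ordered partition of each layer, with no arc from a later part to an earlier one. Theorem 4 implies this by adding the uncovered vertices to the last part. We use the stronger Yes case for Theorem 1(d).

### The starting point

Our source of hardness is OpenAI's theorem on uniform sparsest cut [22], in the form stated by Bonnet [6, Lemma 3]. Write $w(\partial S)$ for the total weight of the edges with exactly one end in $S$.

**Theorem A** ([22], [6]). Let $\eta=1/40000$. For every integer $h\ge1$ there are a constant $W(h)$ and a polynomial-time reduction from 3-CNF formulas to graphs $(V,w)$ with nonnegative rational edge weights of total at most $W(h)$, such that the following holds. Let $\mu$ be the uniform measure on $V$.

- If the formula is satisfiable, some $S\subseteq V$ has $\eta\le\mu(S)\le1-\eta$ and $w(\partial S)\le1$.
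- Otherwise, $w(\partial S)\ge h\,\mu(S)(1-\mu(S))$ for every $S\subseteq V$.

Both sources are 2026 preprints. We use them only through this statement, which we do not reprove. Theorem 3 also uses Zuckerman's dispersers, stated in Section 6, and standard explicit expanders.

### The idea

Theorem A does not by itself give a disperser, since $W(h)$ may be enormous compared with $h$. Even in the No case, a balanced cut may cross only a tiny fraction of the edge weight.

Sample $k$ independent edges, allowing loops, so that each crosses the Yes cut $S$ with probability $O(\theta)$. Join this tuple of edges to every tuple of vertices obtained by choosing one end of each edge and then changing $r=k\theta$ coordinates arbitrarily.

The number of coordinates in $S$ fluctuates on the scale $\sqrt k$. Within a typical neighbourhood it varies by only $O(r)$. So when $r\ll\sqrt k$, slicing by this number separates the graph.

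In the No case, the freedom to choose ends is worth $h$ times more. Section 2 shows that when $hr^2\gg k$, every set of constant measure reaches almost every edge tuple. For large $h$, both conditions on $r$ can hold at once. Further layers use pairs of edges, pairs of pairs, and so on.

## 2. A product inequality

The proof of the next lemma uses the induction on coordinates of Talagrand [26], in the infimum-convolution form of Maurey [21]. For related uses of coordinate sums in graph powers, see Alon, Boppana and Spencer [1].

Let $\Omega$ be a finite set. For $x\in\Omega^k$ and $y=((y_i^0,y_i^1))_{i\le k}\in(\Omega^2)^k$, put
$$\Delta(x,y)=\#\{i:x_i\notin\{y_i^0,y_i^1\}\},\qquad \Delta(A,y)=\min_{x\in A}\Delta(x,y).$$

**Lemma 5.** Let $Y^0,Y^1$ be jointly distributed elements of $\Omega$, each with law $\pi$. Let $0<t\le1$ and $\alpha\ge0$. Suppose that
$$\mathbb E|f(Y^0)-f(Y^1)|\ge 6t\,(\operatorname{Var}_\pi f-\alpha)\qquad\text{for all }f:\Omega\to[0,1].\tag{1}$$
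Let $Y$ consist of $k$ independent copies of $(Y^0,Y^1)$. Then every nonempty $A\subseteq\Omega^k$ satisfies
$$\pi^k(A)\cdot\mathbb E\,e^{t\Delta(A,Y)}\le e^{3kt^2\alpha}.$$

*Proof.* Put $\Lambda=e^{3t^2\alpha}$. For $g:\Omega^k\to(0,\infty)$ define
$$T_kg(y)=\max_x g(x)e^{-t\Delta(x,y)}.$$
We prove by induction on $k$ that
$$\mathbb E_{\pi^k}[g]\cdot\mathbb E\big[1/T_kg(Y)\big]\le\Lambda^k.\tag{2}$$

*One coordinate.* Normalize so that $\max g=1$. Define $f:\Omega\to[0,1]$ by $e^{-tf}=\max(g,e^{-t})$. Then $g\le e^{-tf}$, and
$$T_1g(Y)=\max\{g(Y^0),g(Y^1),e^{-t}\}=e^{-tZ},\qquad Z=\min\{f(Y^0),f(Y^1)\}.$$
Write $m=\mathbb E_\pi f$, $v=\operatorname{Var}_\pi f$ and $D=\mathbb E|f(Y^0)-f(Y^1)|$. We have $\mathbb EZ=m-D/2$. Since $Z$ equals one of $f(Y^0)$ and $f(Y^1)$, we also have $\mathbb E(Z-m)^2\le2v$.

The inequality $e^s\le1+s+s^2$ for $|s|\le1$ gives
$$\mathbb E e^{t(Z-m)}\le e^{-tD/2+2t^2v},\qquad \mathbb E_\pi e^{-t(f-m)}\le e^{t^2v}.$$
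The left side of (2) is therefore at most $e^{3t^2v-tD/2}$. By (1), this is at most $\Lambda$.

*Induction step.* For $z\in\Omega$ let $g_z=g(\cdot,z)$ and $G(z)=\mathbb E_{\pi^{k-1}}g_z$. For every $z$,
$$T_kg(y',y_k)\ge e^{-t\Delta(z,y_k)}\,T_{k-1}g_z(y').$$
Fix $y_k$, take reciprocals, and average over the first $k-1$ coordinates. The induction hypothesis gives
$$\mathbb E\frac1{T_kg(Y',y_k)}\le\min_z\frac{\Lambda^{k-1}e^{t\Delta(z,y_k)}}{G(z)}=\frac{\Lambda^{k-1}}{T_1G(y_k)}.$$
Average over $y_k$ and apply the one-coordinate case to $G$. This proves (2).

Finally, take $g=1$ on $A$ and $g=e^{-tk}$ elsewhere. Then $\mathbb E g\ge\pi^k(A)$. Since $\Delta\le k$, we have $T_kg(y)=e^{-t\Delta(A,y)}$, and (2) gives the lemma. ∎

## 3. Proof of Theorem 4

### 3.1 Parameters

Choose positive integers $b$ and $\lambda$ with
$$\frac{2000+2^{d+2}}{\sqrt b}\le\frac\delta2,\qquad e^{1-\lambda}<\frac{\delta^2}4.\tag{3}$$
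Apply Theorem A with $h=3b^2\lambda$ to obtain $(V,w)$. Let $W\ge W(h)$ be a fixed positive integer, and set
$$r=6\lambda^2W,\qquad k=b^2r^2,\qquad \theta=\frac rk,\qquad t=\frac\lambda r=\frac{\theta h}3.$$
These are constants depending only on $d$ and $\delta$.

Let $\alpha=2\theta\sum_{\{u,v\}}w_{uv}$. Then $\alpha\le2\theta W=1/(3b^2\lambda^2)$, so
$$\alpha\le\tfrac13,\qquad t\le\tfrac16,\qquad 3kt^2\alpha\le1.\tag{4}$$

### 3.2 A weighted layered digraph

Define a symmetric probability distribution $P$ on $V\times V$ by
$$P(u,v)=\theta w_{uv}\quad(u\ne v),\qquad P(u,u)=(1-\alpha)\mu(u).$$
Its marginal $\pi_0$ is the sum of $(1-\alpha)\mu$ and a nonnegative measure of mass $\alpha$. In particular, $\pi_0$ has full support.

Let $\Omega_j=V^{2^j}$, so that $\Omega_{j+1}=\Omega_j\times\Omega_j$. The *root* of an element of $\Omega_j$ is its first entry. Given the law $\pi_j$ on $\Omega_j$, define $\pi_{j+1}$ by the following experiment.

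1. Draw $(u,v)$ from $P$.
2. Independently draw $\omega^0$ from $\pi_j$ conditioned on root $u$, and $\omega^1$ from $\pi_j$ conditioned on root $v$.
3. Output $(\omega^0,\omega^1)$.

By induction, the root has law $\pi_0$ under every $\pi_j$. Hence both $\omega^0$ and $\omega^1$ have law $\pi_j$.

For $0\le j\le d$, layer $j$ is the set $\Omega_j^k$ with the measure $\pi_j^k$. Put an arc from $x\in\Omega_j^k$ to $y\in\Omega_{j+1}^k$ exactly when $\Delta(x,y)\le r$.

### 3.3 Soundness

Suppose that the formula is unsatisfiable.

**Lemma 6.** For each $j<d$, the pair $(\omega^0,\omega^1)\sim\pi_{j+1}$ satisfies (1) with $\pi=\pi_j$.

*Proof.* Let $f:\Omega_j\to[0,1]$. Let $\bar f(u)$ and $\sigma^2(u)$ be its mean and variance under $\pi_j$ conditioned on root $u$. We split $\mathbb E|f(\omega^0)-f(\omega^1)|$ according to whether the two roots agree. In both parts we use $|s|\ge s^2$ for $|s|\le1$.

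Given equal roots, the two samples are independent and identically distributed. By (4), this part is at least
$$2(1-\alpha)\,\mathbb E_\mu\sigma^2\ge6t\,\mathbb E_\mu\sigma^2.$$

For distinct roots, put $S_s=\{u:\bar f(u)>s\}$. By Jensen's inequality and Theorem A, this part is at least
$$\begin{aligned}
2\theta\sum_{\{u,v\}}w_{uv}|\bar f(u)-\bar f(v)|
&=2\theta\int_0^1w(\partial S_s)\,ds\\
&\ge2\theta h\int_0^1\mu(S_s)(1-\mu(S_s))\,ds\\
&=\theta h\,\mathbb E_{(u,v)\sim\mu^2}|\bar f(u)-\bar f(v)|\\
&\ge 2\theta h\operatorname{Var}_\mu\bar f=6t\operatorname{Var}_\mu\bar f.
\end{aligned}$$

Now put $m=\mathbb E_\mu\bar f$. Since $(f-m)^2\le1$, the decomposition of $\pi_0$ gives
$$\operatorname{Var}_{\pi_j}f\le\mathbb E_{\pi_j}(f-m)^2\le\mathbb E_\mu\sigma^2+\operatorname{Var}_\mu\bar f+\alpha.$$
Adding the two parts proves (1). ∎

Let $A\subseteq\Omega_j^k$ and $B\subseteq\Omega_{j+1}^k$ be nonempty sets with no arc from $A$ to $B$. Then $\Delta(A,y)>r$ for every $y\in B$. Lemma 5, together with (3) and (4), yields
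$$\pi_j^k(A)\,\pi_{j+1}^k(B)\le e^{3kt^2\alpha-tr}\le e^{1-\lambda}<\delta^2/4.$$
Thus any two sets of measure at least $\delta/2$ in consecutive layers are joined by an arc.

### 3.4 Completeness

Suppose that the formula is satisfiable, and let $S$ be the set from Theorem A. For $x\in\Omega_j^k$, define
$$\begin{aligned}
F^-(x)&=\#\{i:\text{every entry of }x_i\text{ is in }S\},\\
F(x)&=\#\{i:\text{the root of }x_i\text{ is in }S\},\\
F^+(x)&=\#\{i:\text{some entry of }x_i\text{ is in }S\}.
\end{aligned}$$
Associate with $x$ the interval
$$J(x)=[F^-(x)-jr,\;F^+(x)+jr],$$
which contains $F(x)$.

*The intervals are nested along arcs.* If $x\to y$ is an arc, then $x_i$ is one of the two halves of $y_i$ for all but $r$ indices. Hence $F^-(x)\ge F^-(y)-r$ and $F^+(x)\le F^+(y)+r$. It follows that
$$J(x)\subseteq J(y).\tag{5}$$

*The intervals are usually short.* Let $\beta_j$ be the $\pi_j$-probability of having entries both in $S$ and outside $S$. Then $\beta_0=0$. A pair drawn from $P$ is separated by $S$ with probability $2\theta w(\partial S)\le2\theta$. So $\beta_{j+1}\le2\beta_j+2\theta$, and $\beta_j\le2\theta(2^j-1)$.

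The expected length of $J(x)$ is therefore $k\beta_j+2jr\le2^{d+2}r$. With $\ell=r\sqrt b$, Markov's inequality gives
$$\Pr[\operatorname{length}J(x)>\ell]\le2^{d+2}/\sqrt b.\tag{6}$$

*The count $F$ is spread out.* In every layer, $F$ has the same law $\operatorname{Bin}(k,p)$, where $p=\pi_0(S)$. Both $p$ and $1-p$ are at least $\eta/2$, so $p(1-p)\ge\eta/4$. By the standard bound on binomial probabilities, every value of $F$ has probability at most
$$\frac1{\sqrt{kp(1-p)}}\le\frac{400}{br}=:\zeta.$$

For $1\le a<q$, let $\tau_a$ be the least element of $\mathbb Z+\frac12$ with $\Pr[F<\tau_a]\ge a/q$. Put $\tau_0=-\infty$ and $\tau_q=\infty$. The intervals $U_a=(\tau_{a-1},\tau_a)$ are disjoint, and $\Pr[F\in U_a]\ge1/q-\zeta$. Define
$$I_a=\{x:J(x)\subseteq U_a\}.$$
These sets are pairwise disjoint. By (5), they are ideals.

A point $x$ belongs to $I_a$ if $F(x)\in U_a$, the distance from $F(x)$ to both ends of $U_a$ exceeds $\ell$, and $J(x)$ has length at most $\ell$. At most $2\ell+2$ integers in $U_a$ fail the distance condition. By (6) and (3), the measure of $I_a$ in each layer is at least
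$$\frac1q-(2\ell+3)\zeta-\frac{2^{d+2}}{\sqrt b}\ \ge\ \frac1q-\frac{2000+2^{d+2}}{\sqrt b}\ \ge\ \frac1q-\frac\delta2.$$

### 3.5 Removing the weights

Each layer has at most $M=|V|^{2^dk}$ points. Their probabilities are rationals computable in polynomial time. Let $n$ be the least multiple of the prescribed integer with $n\ge2M/\delta$.

In each layer, round the numbers $n\pi_j^k(x)$ up or down to integers $n_x$ with sum $n$. Replace $x$ by $n_x$ copies, and let the copies inherit all arcs. For every set $A$ of points in layer $j$,
$$\Big|\frac1n\sum_{x\in A}n_x-\pi_j^k(A)\Big|\le\frac Mn\le\frac\delta2.$$

In the satisfiable case, the copies of $I_1,\dots,I_q$ are ideals of the required size. In the unsatisfiable case, any $\delta n$ copies in a layer come from a set of measure at least $\delta/2$, so Section 3.3 supplies the required arc. This proves Theorem 4. ∎

## 4. Scheduling: proof of Theorem 1

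In Sections 4 and 5 we take $\delta=q^{-3}$ and $n$ divisible by $q^3$. Put
$$\kappa=(1/q+1/q^2)\,n.$$

In the Yes case, define *classes* $C_a=I_a$ for $a<q$, and let $C_q$ contain all other vertices. Each class is disjoint from $q-1$ of the ideals. This gives:

> **(Y)** $|C_a\cap L_j|\le\kappa$ for all $a,j$, and an arc from $C_a$ to $C_{a'}$ has $a\le a'$.

The No case gives:

> **(N)** Any $\delta n$ vertices of $L_{j+1}$ together have more than $(1-\delta)n$ in-neighbours.

The reduction in Section 4.1 is the standard one, as in [3]. Section 4.2 adapts and combines the reductions of [4].

### 4.1 One machine: part (a)

Take $d=1$. Vertices of $L_0$ are jobs of length 1 and weight 0. Vertices of $L_1$ are jobs of length 0 and weight 1. Arcs are precedence constraints. This is also the minimum latency set cover instance on $L_0$ whose sets are the in-neighbourhoods of the vertices of $L_1$.

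In the Yes case, process the classes in order. By (Y), the cost is at most
$$\sum_{a=1}^q\kappa\cdot a\kappa=\frac{n^2}2\Big(1+\frac1q\Big)^3.\tag{7}$$

In the No case, (N) shows that fewer than $\delta n$ jobs of $L_1$ finish by time $(1-\delta)n$. Every schedule therefore costs at least $(1-\delta)^2n^2$. The ratio tends to 2 as $q\to\infty$. ∎

### 4.2 Identical and related machines: parts (b) and (c)

A job of size $p$ takes time $p/\sigma$ on a machine of speed $\sigma$. With preemption, a job may be interrupted and moved, but it runs on at most one machine at a time.

Fix $K\ge1$ and an integer $u\ge5$. Take $q=Ku$ and $d=q-1$. For $1\le i\le K$, put
$$\sigma_i=q^{2(i-1)},\qquad R_i=q^{4(K-i)+2}.$$
Machine group $i$ has $(q+3)nR_i/q^2$ machines of speed $\sigma_i$.

Layer $j$ has *type* $1+(j\bmod K)$. Replace each vertex in a layer of type $i$ by a *block* consisting of:

- a chain of $u-1$ jobs of size $\sigma_K$; followed by
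- $R_i$ mutually independent *parallel jobs* of size $\sigma_i$.

For every arc $x\to y$, all jobs of block $x$ precede all jobs of block $y$. When $K=1$, the machines are identical and all jobs have size 1. So part (b) is the case $K=1$.

**Yes case.** Use unit time slots numbered from 1. A block in $C_a\cap L_j$ occupies the $u$ slots starting with slot $ju+a$. Its chain runs on group $K$ in the first $u-1$ slots. Its parallel jobs run in the last slot, on the group of its type. By (Y), all precedence constraints hold.

For two layers of the same type, the values of $ju$ differ by a multiple of $q$. So in each slot, group $i$ receives parallel jobs from at most one pair $(j,a)$. They need at most $\kappa R_i=(q+1)nR_i/q^2$ machines.

Since $R_K=q^2$, at least $2n$ machines of group $K$ remain. For each $a$, at most one layer is active in a given slot. So there are at most $q\kappa\le2n$ chain jobs in that slot, and they fit. This nonpreemptive schedule has makespan at most $q(u+1)$.

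**No case.** Consider any schedule, possibly preemptive. Let $T_j$ be the $\delta n$-th smallest starting time of a block in $L_j$, and let $T_{d+1}$ be the makespan.

Fewer than $\delta n$ blocks of $L_j$ start before $T_j$. More than $(1-\delta)n$ of them finish by $T_{j+1}$: this follows from (N) for $j<d$, and is trivial for $j=d$. Hence at least $(1-2\delta)n$ blocks of $L_j$ run all their parallel jobs within
$$[T_j+u-1,\;T_{j+1}].$$
If the layer has type $i$, those jobs have total size at least $(1-2\delta)nR_i\sigma_i$.

We bound the rate at which they can be processed. The products $R_i\sigma_i$ decrease geometrically with ratio $q^{-2}$. So groups $i,\dots,K$ have total speed at most
$$\frac{q+3}{q^2-1}\,nR_i\sigma_i.$$
The slower groups can run at most $nR_i$ of these jobs at once, each at speed at most $\sigma_i/q^2$. The total rate is thus at most
$$\frac{q+4}{q^2-1}\,nR_i\sigma_i\le\frac{nR_i\sigma_i}{q-4}.$$
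It follows that
$$T_{j+1}-T_j\ge u-1+(1-2\delta)(q-4)\ge(K+1)u-6.$$

Summing over the $q$ layers, the makespan is at least $q((K+1)u-6)$. The ratio to the Yes bound tends to $K+1$ as $u\to\infty$. ∎

### 4.3 A uniform communication delay: part (d)

In this model each job runs once. If $x$ precedes $y$ and they run on different machines, then $y$ starts at least $c$ time units after $x$ finishes.

Fix $d$ and take $q=16(d+1)$. The vertices are unit jobs, the arcs are precedence constraints, and the delay is the integer $c=(d+1)\kappa$. Note that $c\le n/8$ and that there are at most $qc$ jobs.

**Yes case.** Each $I_a$ has at most $c$ jobs. Run it on machine $a$ during $[0,c]$, layer by layer. This is feasible because $I_a$ is an ideal. At most $(d+1)q\delta n\le c$ jobs remain. Run them on machine 1 during $[2c,3c]$, again layer by layer. The makespan is at most $3c$, using $q$ machines.

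**No case.** Consider a schedule on any number of machines. Let $X_s$ be the ideal of jobs that start before time $sc$. We prove by induction that
$$|X_s\cap L_s|\le n/2\qquad(0\le s\le d).$$
This is clear for $s=0$. Suppose that it holds for some $s<d$.

Partition $X_{s+1}\setminus X_s$ by machine, using one empty part if this set is empty. Each part has at most $c$ jobs. No arc joins different parts, because all these jobs start in a window of length $c$.

While two parts both have size at most $c$, merge them. At the end, every part has size at most $2c$, and all but at most one have size greater than $c$. So there are at most $q$ parts.

For each part $Y$, the set $X_s\cup Y$ is an ideal. It contains at most $n/2+2c\le(1-\delta)n$ vertices of $L_s$. By (N), it contains fewer than $\delta n$ vertices of $L_{s+1}$. Taking the union over the parts gives
$$|X_{s+1}\cap L_{s+1}|\le q\delta n\le n/2,$$
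which completes the induction.

Thus some job starts at time $dc$ or later. The gap is at least $d/3$, with either $q$ machines or unlimited machines, and $d$ is arbitrary. ∎

## 5. Matroid ordering: proof of Theorem 2

Write $\rho=R_0/R_1$ with positive integers $R_0<R_1$. Take $d=1$. Below, $o(1)$ refers to $q\to\infty$ with $R_0,R_1$ fixed.

First compute a maximum matching between $L_0$ and $L_1$. Its unmatched vertices span no arc. If it has fewer than $(1-\delta)n$ edges, the input cannot be a No instance, and we have decided it. Otherwise delete the unmatched vertices. Each layer now has $n'\ge(1-\delta)n$ vertices, and there is a perfect matching.

Make $R_0$ copies of each vertex of $L_0$ and $R_1$ copies of each vertex of $L_1$, with inherited adjacency. Let $E$ be the set of copies of $L_1$, and put $N=|E|=R_1n'$. For $X\subseteq E$, let $\operatorname{rk}(X)$ be the maximum size of a matching from $X$ to the copies of $L_0$. This is the rank function of a transversal matroid.

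If $X$ contains $x_y$ copies of each vertex $y$, the perfect matching shows that
$$\operatorname{rk}(X)\ge\sum_y\min(x_y,R_0)\ge\rho|X|.$$
Since $L_0$ has $\rho N$ copies in total, $\operatorname{rk}(E)=\rho N$. So the matroid has the stated properties.

**Yes case.** Order $E$ by class. At most $R_1\kappa$ prefixes end in class $a$. By (Y), each has rank at most $R_0a\kappa$. By (7), the cost is at most
$$R_0R_1\frac{n^2}2\Big(1+\frac1q\Big)^3=\Big(\frac\rho2+o(1)\Big)N^2.$$

**No case.** Take a maximum matching from a set $X\subseteq E$. The unmatched elements of $X$ are not adjacent to the unmatched copies of $L_0$. One of these two sets therefore comes from fewer than $\delta n$ original vertices, and has fewer than $\delta R_1n$ elements. Hence
$$\operatorname{rk}(X)\ge\min(|X|,\rho N)-\delta R_1n.$$
Every ordering costs at least
$$\sum_{i=1}^N\min(i,\rho N)-\delta R_1nN\ge\Big(\rho-\frac{\rho^2}2-o(1)\Big)N^2.$$
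The ratio of the two bounds tends to $2-\rho$. ∎

## 6. Bicliques: proof of Theorem 3

For $d=1$ and $q=2$, the bipartite complement of the graph in Theorem 4 has a balanced biclique with sides $(1/2-\delta)n$ in the Yes case. It has none with sides $\delta n$ in the No case. Manurangsi [19] amplifies such a gap with the randomized graph product of Berman and Schnitger [5].

We make the amplification deterministic. As in earlier derandomized products [10, 27], we use expander walks and dispersers. Here the walks act as shifts, which preserve the large biclique in the Yes case. We need the following form of Zuckerman's strong disperser theorem.

**Theorem B** ([27]). For every $\gamma>0$ there is $c_\gamma$ with the following property. For each fixed $s\in(0,1/2)$ and all sufficiently large powers of two $N$, there is a polynomial-time computable map
$$\Phi:[N]\times[D]\to[M],\qquad D\le c_\gamma\frac{\log N}{\log(1/s)},\qquad M=N^{\Omega(1)},$$
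such that every $X\subseteq[N]$ with $|X|\ge N^\gamma$ satisfies $|\Phi(X,i)|\ge sM$ for some $i\in[D]$.

We also use an explicit expander $H$ on $\mathbb Z_n$, of absolute constant degree $D_0$, in which any two sets of size at least $n/6$ are joined by an edge.

Given sets $S_1,\dots,S_D\subseteq\mathbb Z_n$ of size at least $n/3$, there is a walk $(g_1,\dots,g_D)$ in $H$ with $g_i\in S_i$ for every $i$. Indeed, if at least $n/6$ endpoints are reachable at step $i$, their neighbourhood misses fewer than $n/6$ vertices. So at least $n/6$ endpoints in $S_{i+1}$ are reachable.

**Construction.** Fix a small $\gamma>0$. Choose $\delta\le1/6$ so small that Theorem B with $s=2\delta$ gives $D_0^D\le N^\gamma$. Apply Theorem 4 with $d=1$, $q=2$ and this $\delta$, and identify each layer with $\mathbb Z_n$. Choose $N$ polynomial in $n$ with $N^\gamma\ge n$ and $M\ge n$.

The graph $H$ has at most $nD_0^D\le N^{2\gamma}$ walks $g=(g_1,\dots,g_D)$. For $x\in[N]$ and such a walk, define
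$$\Pi(x,g)=\{\Phi(x,i)+g_i\bmod n:\ i\in[D]\}.$$
Build a bipartite graph in which each side consists of all pairs $(x,g)$. Join $(x,g)$ on the left to $(x',g')$ on the right when there is no arc from $\Pi(x,g)\subseteq L_0$ to $\Pi(x',g')\subseteq L_1$. This graph has at most $2N^{1+2\gamma}$ vertices.

**Yes case.** The sets $A=I_1\cap L_0$ and $B=I_2\cap L_1$ have size at least $n/3$, and no arc joins them. For each $x$, apply the walk property to the sets $A-\Phi(x,i)$. This gives a walk $g$ with $\Pi(x,g)\subseteq A$. The same argument applies to $B$. So there is a biclique with $N$ vertices on each side.

**No case.** Given a biclique, take the union of the sets $\Pi(x,g)$ on each side. No arc joins the two unions, so one of them, call it $T$, has fewer than $\delta n$ elements.

Fix a walk $g$, and let $X=\{x:\Pi(x,g)\subseteq T\}$. For every $i$,
$$|\Phi(X,i)|\le|T|\lceil M/n\rceil<2\delta M.$$
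Theorem B gives $|X|<N^\gamma$. Summing over the walks, that side of the biclique has fewer than $N^{3\gamma}$ vertices. The biclique therefore has fewer than $N^{1+5\gamma}$ edges.

The gaps are at least $N^{1-3\gamma}$ for balanced biclique and $N^{1-5\gamma}$ for edge biclique. Taking $\gamma$ small in terms of $\varepsilon$ proves the theorem. ∎

## References

1. N. Alon, R. Boppana, J. Spencer. An asymptotic isoperimetric inequality. *GAFA*, 1998.
2. C. Ambühl, M. Mastrolilli, O. Svensson. Inapproximability results for maximum edge biclique, minimum linear arrangement, and sparsest cut. *SIAM J. Comput.*, 2011.
3. N. Bansal, S. Khot. Optimal long code test with one free bit. *FOCS*, 2009.
4. A. Bazzi, A. Norouzi-Fard. Towards tight lower bounds for scheduling problems. *ESA*, 2015. arXiv:1507.01906.
5. P. Berman, G. Schnitger. On the complexity of approximating the independent set problem. *Inform. Comput.*, 1992.
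6. É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.
7. F. Chudak, D. Shmoys. Approximation algorithms for precedence-constrained scheduling problems on parallel machines that run at different speeds. *J. Algorithms*, 1999.
8. S. Davies, J. Kulkarni, T. Rothvoss, S. Sandeep, J. Tarnawski, Y. Zhang. On the hardness of scheduling with non-uniform communication delays. *SODA*, 2022.
9. S. Davies, J. Kulkarni, T. Rothvoss, J. Tarnawski, Y. Zhang. Scheduling with communication delays via LP hierarchies and clustering. *FOCS*, 2020.
10. N. Alon, U. Feige, A. Wigderson, D. Zuckerman. Derandomized graph products. *Comput. Complexity*, 1995.
11. M. Farhadi, S. Gupta, S. Sun, P. Tetali, M. C. Wigal. Hardness and approximation of submodular minimum linear ordering problems. arXiv, 2021.
12. R. L. Graham. Bounds for certain multiprocessing anomalies. *Bell System Tech. J.*, 1966.
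13. V. Guruswami, X. Ren, S. Tang. Inapproximability of unique-machine precedence scheduling for unit-length jobs. arXiv:2607.26590, 2026.
14. L. Hall, A. Schulz, D. Shmoys, J. Wein. Scheduling to minimize average completion time: off-line and on-line approximation algorithms. *Math. Oper. Res.*, 1997.
15. J. A. Hoogeveen, J. K. Lenstra, B. Veltman. Three, four, five, six, or the complexity of scheduling with communication delays. *Oper. Res. Lett.*, 1994.
16. S. Iwata, P. Tetali, P. Tripathi. Approximating minimum linear ordering problems. *APPROX*, 2012.
17. J. K. Lenstra, A. H. G. Rinnooy Kan. Complexity of scheduling under precedence constraints. *Oper. Res.*, 1978.
18. S. Li. Scheduling to minimize total weighted completion time via time-indexed linear programming relaxations. *FOCS*, 2017.
19. P. Manurangsi. Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the Small Set Expansion Hypothesis. arXiv:1705.03581, 2017.
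20. P. Manurangsi. On the computational complexity of (extended) threshold dimension and (semi-)ladder index. arXiv:2607.28355, 2026.
21. B. Maurey. Some deviation inequalities. *GAFA*, 1991.
22. OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, github.com/openai/math, September 24, 2026.
23. OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 23, 2026.
24. P. Schuurman, G. Woeginger. Polynomial time approximation algorithms for machine scheduling: ten open problems. *J. Scheduling*, 1999.
25. O. Svensson. Conditional hardness of precedence constrained scheduling on identical machines. *STOC*, 2010.
26. M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS*, 1995.
27. D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. *Theory of Computing*, 2007.
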